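\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\title{Mordell--Lang plus Bogomolov for the Specialization of Mordell--Weil Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hh}{\hat h}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

Let $\cA$ be an abelian scheme over a smooth quasi-projective variety $X/\Qb$, with generic fiber $A$ over $F=\Qb(X)$. Every point $x\in X(\Qb)$ gives a specialization homomorphism
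$$\spe_x:\cA(X)\longrightarrow\cA_x(\Qb),\quad\sigma\longmapsto\sigma(x).$$
N\'eron \cite{Ner} proved that it is injective on a given finitely generated subgroup for all points over a number field outside a thin set, and Masser \cite{Mas} showed that the exceptions are sparse. Over a curve, Silverman \cite[Theorem C]{Sil} proved much more.

\begin{thm}[Silverman]
If $X$ is a curve and the $F/\Qb$-trace of $A$ is trivial, then the points $x\in X(\Qb)$ at which $\spe_x$ is not injective have bounded height.
\end{thm}

If $\dim X>1$, each of the infinitely many equations $\sigma(x)=0$ may define a hypersurface, and their union may be Zariski dense. Ge \cite{Ge} bounded the height of the exceptional points outside a proper closed subset, when every geometric simple factor of $A$ has maximal variation and dimension at least $\dim X$. Barroero--Capuano--Ge--Tropeano \cite{BCGT} proved non-density when these dimensions exceed $\dim X$. Elliptic curves over a surface are outside the scope of both theorems; see \cite{Hol,Won} for related work. In this article we prove the analog of the Mordell--Lang and Bogomolov conjectures for the exceptional set, with no condition on dimension or variation.

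\begin{thm}
\label{Main}
Let $G/\Qb$ be a semiabelian variety, $X\subseteq G$ a dense open subset, and $\cA/X$ an abelian scheme with $\mathrm{Hom}_F(G_F,A)=0$. For any subgroup $\Gamma\subseteq G(\Qb)$ of finite rank, there is $\epsilon>0$ such that
$$\{x\in X(\Qb)\cap\Gamma_\epsilon:\spe_x\text{ is not injective}\}$$
lies in a finite union of translates of proper semiabelian subvarieties of $G$. In particular, this set is finite if $G$ is a simple abelian variety.
\end{thm}

Here $\hh$ denotes the canonical height on $G$, and following Poonen \cite{Poo} we write
$$\Gamma_\epsilon=\{\gamma+z:\gamma\in\Gamma,\ z\in G(\Qb),\ \hh(z)\le\epsilon\}.$$
The hypothesis is necessary. If $u:G_F\to A$ is non-zero, then for every $x$ the section $y\mapsto u(y-x)$ is a non-zero element of $\ker\spe_x$. For $G=\Gm^n$ the hypothesis always holds. So independent points on any abelian variety over $\Qb(t_1,\dots,t_n)$ stay independent, outside finitely many proper cosets, when the $t_i$ are specialized to numbers of small height, or to numbers $\zeta2^a3^b$ with $\zeta$ a root of unity and $a,b\in\Q$.

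Theorem \ref{Main} will be deduced from a height inequality, which also applies to ramified covers of $G$.

\begin{thm}
\label{main}
Let $f:X\to G$ be a dominant generically finite morphism to a semiabelian variety of dimension $n\ge1$, and $\cA/X$ an abelian scheme. Suppose that the $F/F_B$-trace of $A$ is trivial for every semiabelian subvariety $B\ne0$ of $G$. For any subgroup $\Gamma\subseteq G(\Qb)$ of finite rank, there are $\epsilon>0$ and a dense open subset $X'\subseteq X$ such that
$$\hh_{\cL}(\sigma(x))\ge\epsilon\Vert\sigma\Vert^2(1+h(x))$$
for all $\sigma\in\cA(X)$ and all $x\in X'(\Qb)$ with $f(x)\in\mathcal C(\Gamma,\epsilon)$.
\end{thm}

The field $F_B$ is the algebraic closure of $\Qb(G/B)$ in $F$. We refer to \cite{Con} for traces. The case $B=G$ and the Lang--N\'eron theorem show that $\Lambda=\cA(X)$ is finitely generated, and $\Vert\cdot\Vert$ is any norm on $\Lambda_\R=\Lambda\otimes\R$. The function $\hh_\cL$ is the fiberwise N\'eron--Tate height of a symmetric relatively ample line bundle $\cL$, and $h\ge0$ is the Weil height of a projective embedding of $X$. Finally,
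$$\mathcal C(\Gamma,\epsilon)=\{\gamma+z:\gamma\in\Gamma,\ z\in G(\Qb),\ \hh(z)\le\epsilon(1+\hh(\gamma))\}$$
contains $\Gamma_\epsilon$. The opposite inequality holds with another constant, so the order of magnitude is exact. Our $\epsilon$ and $X'$ are not effective.

These are statements on unlikely intersections. Over curves, finiteness theorems of this type are due to Barroero--Capuano \cite{BC1,BC2}, and DeMarco--Mavraki \cite{DM} treated small points on elliptic surfaces. Proofs of Vojta's conjecture for points of bounded degree were announced recently (cf.\ the introduction of \cite{Lev}). We do not use them, and the points considered here have unbounded degree.

For points of large height we use the method of Vojta and Faltings \cite{Fal,Voj}, with the product theorem as the zero estimate. The auxiliary line bundle contains a term coming from a section of $\cA$. Its bigness is detected by the Betti form, as in Dimitrov--Gao--Habegger \cite{DGH}. The construction of the auxiliary section by Siu's inequality for adelic line bundles is taken from Yu \cite{Yu} and Yuan \cite{Yuan25}. Levin \cite{Lev} applied the Vojta--Faltings method in a related way to greatest common divisors on abelian surfaces.

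For points of bounded height we compare two equidistribution measures, as Ullmo \cite{Ull} and Zhang \cite{Zha98} did for the Bogomolov conjecture and DeMarco--Mavraki \cite{DM} did for real combinations of sections. We work with the adelic line bundles of Yuan--Zhang \cite{YZ}, and treat non-split $G$ by an asymptotic argument in the spirit of K\"uhne \cite{Kuh}. Both parts end with a rigidity property of Betti forms. We prove these properties using monodromy and Calabi's diastasis \cite{Cal}.

Varieties are irreducible, and we fix an embedding $\Qb\subset\CC$. A sequence is \emph{generic} if every proper closed subset contains only finitely many of its terms. Unless otherwise stated, we are in the setting of Theorem \ref{main}. After shrinking $X$ and replacing $\cL$ by a power, we assume that $f$ is finite \'etale onto an open subset $U\subseteq G$, that $\cA\subseteq\PP^r\times X$, and that $\cL=\cO(1)$ is rigidified. We replace $\Lambda$ by a free complement of its torsion subgroup. The letter $C$ denotes positive constants which may change from line to line.

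\section{Heights and Betti forms}

This section first collects what we need on adelic line bundles \cite{Zha95,YZ} and canonical heights. Then we prove the two rigidity properties.

Line bundles have rational coefficients. All data are defined over a number field $K$, which may be enlarged. Heights, arithmetic intersection numbers and arithmetic volumes are divided by $[K:\Q]$, and $n_v=[K_v:\Q_v]/[K:\Q]$. A real number $c$ also denotes the trivial bundle with $\Vert1\Vert=e^{-c}$ at the archimedean places. A section is \emph{small} if its supremum norm is at most $1$ at every place. We write $\bar L_1\preceq\bar L_2$ if $\bar L_2-\bar L_1$ is the sum of a nef adelic line bundle and one of which some multiple has a non-zero small section. Intersection numbers of nef adelic line bundles are monotone for $\preceq$. On a projective variety, a semipositive adelic line bundle with non-negative height function is nef.

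Let $\bar L_1,\bar L_2$ be nef adelic line bundles on a quasi-projective variety of dimension $w$. Yuan's arithmetic version of Siu's inequality (\cite{Yuan08}, \cite[Theorem 5.2.2]{YZ}) states that
\begin{equation}
\label{siu}
\widehat{\mathrm{vol}}(\bar L_1-\bar L_2)\ge\bar L_1^{w+1}-(w+1)\bar L_1^w\bar L_2.
\end{equation}
If $\widehat{\mathrm{vol}}(\bar L)>0$, then a multiple of $\bar L$ has a non-zero small section, and every generic sequence satisfies the fundamental inequality \cite[Theorem 5.3.3]{YZ}
\begin{equation}
\label{fund}
\liminf_jh_{\bar L}(x_j)\ge\frac{\widehat{\mathrm{vol}}(\bar L)}{(w+1)\mathrm{vol}(\tilde L)}.
\end{equation}
Here $\tilde L$ is the geometric part of $\bar L$.

Write $G$ as an extension of an abelian variety $G_0$ of dimension $g$ by $\Gm^t$. Let $\bar G$ be the associated $(\PP^1)^t$-bundle over $G_0$, $M=\sum_{\nu=1}^t(M_{\nu,0}+M_{\nu,\infty})$ its boundary divisor, and $N$ the pull-back of a symmetric ample line bundle on $G_0$. Then $H=M+N$ is ample. Translations and multiplications by positive integers extend to $\bar G$. The canonical metrics have the following properties (cf.\ \cite{CL,Kuh}). The bundle $\bar N$ is nef, and $\bar N^{g+1}=0$ on $G_0$. The bundle $\bar M$ is semipositive, and its Green function at $v$ is $\sum_\nu|\ell_{\nu,v}|$. Here $\ell_{\nu,v}:G(\CC_v)\to\R$ is a continuous homomorphism extending $\log|z_\nu|_v$ on $\Gm^t$, and it is pluriharmonic if $v$ is archimedean. The functions $\hh_M=h_{\bar M}$ and $\hh_N^{1/2}=h_{\bar N}^{1/2}$ extend to seminorms on $G(\Qb)\otimes\R$, and $\hh=\hh_M+\hh_N$.

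In general $\bar M$ is not nef, but
\begin{equation}
\label{neg}
h_{\bar M}\ge-C_0h_{\bar N}^{1/2}\quad\text{on }\bar G(\Qb)
\end{equation}
for a constant $C_0$. Indeed, $M_{\nu,0}$ and $M_{\nu,\infty}$ are disjoint and have non-negative Green functions, so at any point one of them has non-negative height. The difference of their heights is the canonical height of an algebraically trivial line bundle on $G_0$, which is $O(h_{\bar N}^{1/2})$.

For $x\in X(\Qb)$, the function $\sigma\mapsto\hh_\cL(\sigma(x))$ extends to a semipositive quadratic form $q_x$ on $\Lambda_\R$. The Silverman--Tate theorem \cite[Theorem A]{Sil} gives
$$|\hh_\cL(P)-h_{\PP^r}(P)|\le C(1+h(x)),\quad P\in\cA_x(\Qb).$$
Applying it to a basis of $\Lambda$, we get
\begin{equation}
\label{upper}
q_x(\lambda)\le C\Vert\lambda\Vert^2(1+h(x)).
\end{equation}
Given $\lambda\in\Lambda_\R$, we choose $\sigma_k\in\Lambda$ with $\Vert\sigma_k-k\lambda\Vert\le C$ for $k\ge1$. Then
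\begin{equation}
\label{approx}
q_x(\sigma_k/k)\le2q_x(\lambda)+Ck^{-2}(1+h(x)).
\end{equation}

We say that a sequence $(x_j)$ \emph{approaches} $\Gamma$ if $f(x_j)\in\mathcal C(\Gamma,\epsilon_j)$ with $\epsilon_j\to0$. Since $\hh(\gamma)\le2\hh(\gamma+z)+2\hh(z)$, we then have
\begin{equation}
\label{near}
f(x_j)=\gamma_j+z_j,\quad\gamma_j\in\Gamma,\quad\hh(\gamma_j)=O(1+h(x_j)),\quad\hh(z_j)=o(1+h(x_j)).
\end{equation}

We turn to Betti forms (cf.\ \cite[Section 2]{DGH}). Let $\tilde X$ be the universal cover of $X(\CC)$, and $V$ the real first homology of a fiber of $\cA$. The Betti coordinates of a logarithm of $\sigma\in\Lambda$ form a real analytic map $b_\sigma:\tilde X\to V$. We choose logarithms for a basis and define $b_\lambda$ for $\lambda\in\Lambda_\R$ by linearity. It is equivariant for an affine action of $\pi_1(X)$ on $V$. The linear part of this action is the monodromy, and its cocycle $c_\lambda$ is linear in $\lambda$ and integral for $\lambda\in\Lambda$.

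In a symplectic basis of $V$, write $b_\lambda=(b',b'')$ and let $\tau$ be the period matrix. Then $z=\tau b'+b''$ is holomorphic, and the \emph{Betti form}
$$\omega_\lambda=i\partial\bar\partial\left((\im z)^T(\im\tau)^{-1}\im z\right)$$
descends to $X(\CC)$. It is semipositive, its kernel at each point is $\ker db_\lambda$, and it is the pull-back by $b_\lambda$ of a constant $2$-form on $V$. By \cite[Section 6.1]{YZ}, $\cL$ has a canonical nef adelic extension $\bar\cL$ with height $\hh_\cL$. The bundle $\sigma^*\bar\cL$ is quadratic in $\sigma$, and its archimedean curvature is $\omega_\sigma$.

A \emph{generic coset} of a semiabelian subvariety $B$ is the fiber of $G_\CC\to(G/B)_\CC$ over a point lying in no proper closed subset defined over $\Qb$.

\begin{lem}
\label{mono}
Let $Z$ be a generic coset of some $B\ne0$, and $Y$ a connected component of $f^{-1}(Z)$, with universal cover $\tilde Y$. If $\lambda\ne0$, then the function $b_\lambda$ on $\tilde Y$ is not invariant under the commutator subgroup of $\pi_1(Y)$.
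\end{lem}

\begin{proof}
The function field of $Y$ is the fraction field of $F\otimes_{F_B}\CC$ for an embedding of $F_B$ in $\CC$. Traces commute with this base change \cite[Section 6]{Con}, so $\cA_Y$ has trivial trace over $\CC$. Hence $\cA(Y)$ is finitely generated, and $\pi_1(Y)$ has no non-zero invariant vector in $V$ by the theorem of the fixed part \cite[Section 4.1]{Del}.

Suppose that $\sigma\in\Lambda$ has trivial class in $H^1(\pi_1(Y),V)$. Then a multiple of $\sigma$ has a single-valued logarithm on $Y$. This multiple is divisible in $\cA(Y)$ by every positive integer, so it vanishes on $Y$. As $Y$ dominates $X$ over $\Qb$, we get $\sigma=0$. The map $\lambda\mapsto[c_\lambda]$ is defined over $\Q$, so it is injective on $\Lambda_\R$. Thus the affine action of $\pi_1(Y)$ attached to $\lambda$ has no fixed point.

Let $S$ be the affine span of $b_\lambda(\tilde Y)$, and $S_0$ its space of directions. If the lemma fails, $\pi_1(Y)$ acts on $S$ through its abelianization $\Pi$. Since $S_0$ has no non-zero invariant vector, the augmentation ideal of $\R[\Pi]$ is not in the support of $S_0$. So some $\varrho\in\R[\Pi]$ of augmentation $1$ kills $S_0$. As an affine combination of elements of $\Pi$, $\varrho$ maps $S$ to a single point. This point is fixed, because $\varrho$ commutes with $\Pi$. This is a contradiction.
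\end{proof}

We identify the tangent spaces of $X(\CC)$ with $\mathrm{Lie}\,G_\CC$ by $df$ and translation.

\begin{prop}
\label{rigid}
Let $\lambda\in\Lambda_\R$ be non-zero.
\begin{itemize}
\item[(1)] No non-zero $\xi\in\mathrm{Lie}\,G_\CC$ lies in the kernel of $\omega_\lambda$ at every point of $X(\CC)$.
\item[(2)] The form $\omega_\lambda$ is not the pull-back of a translation invariant form on $G(\CC)$.
\end{itemize}
\end{prop}

\begin{proof}
(1) Suppose that $\xi$ exists. The Zariski closure $B$ of $\exp(\CC\xi)$ is a semiabelian subvariety, so it is defined over $\Qb$. Take $Z$ and $Y$ as in Lemma \ref{mono}. Then $\tilde Y$ is also the universal cover of $Z\cap U$, and $b_\lambda$ is constant along the complex integral curves of $\xi$ in $\tilde Y$.

Let $Z'$ be a divisorial component of $Z\setminus U$. If $\xi$ were everywhere tangent to $Z'$, then $Z'$ would be stable under $\exp(\CC\xi)$, hence under $B$, which is absurd. So near a general point of $Z'$ there are coordinates $(y_1,y_2,\dots)$ with $Z'=\{y_1=0\}$ and $\xi=\partial/\partial y_1$. The small loops around $Z'$ in the variable $y_1$ lie in integral curves. Therefore every meridian $\theta\in\pi_1(Z\cap U)$ of $Z'$ satisfies $b_\lambda\circ\theta=b_\lambda$ on a non-empty open subset of $\tilde Y$, and hence everywhere by analyticity. The meridians generate the kernel of $\pi_1(Z\cap U)\to\pi_1(Z)$. As $\pi_1(Z)$ is abelian, this kernel contains the commutator subgroup of $\pi_1(Y)$. This contradicts Lemma \ref{mono}.

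(2) For $x,y\in\tilde X$, put
$$\mathcal K(x,y)=\frac1{2i}\left(z(x)-\overline{z(y)}\right)^T\left(\tau(x)-\overline{\tau(y)}\right)^{-1}\left(z(x)-\overline{z(y)}\right).$$
This function is holomorphic in $x$ and antiholomorphic in $y$, and $\mathcal K(x,x)$ is the above potential of $\omega_\lambda$. Two potentials differ by the real part of a holomorphic function. So the diastasis
$$\mathcal D(x,y)=\mathcal K(x,x)+\mathcal K(y,y)-\mathcal K(x,y)-\mathcal K(y,x)$$
depends only on $\omega_\lambda$.

We claim that $\mathcal D(x,y)=0$ implies $b_\lambda(x)=b_\lambda(y)$. Subtracting a constant from $b_\lambda$ does not change $\omega_\lambda$, so we may assume that $b_\lambda(y)=0$. Put $W=\tau(x)-\overline{\tau(y)}$, and write $z=z(x)=Wp+q$ with $p,q$ real. Then
\begin{align*}
\mathcal D(x,y)&=(\im z)^T(\im\tau(x))^{-1}\im z-\im(z^TW^{-1}z)\\
&=(\im z)^T\left((\im\tau(x))^{-1}-(\im W)^{-1}\right)\im z+q^T\im(-W^{-1})q.
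\end{align*}
Both matrices in the last line are positive definite, since $\im W=\im\tau(x)+\im\tau(y)$. So $\mathcal D(x,y)=0$ forces $p=q=0$, and the claim follows.

Let $\zeta:\tilde X\to\mathrm{Lie}\,G_\CC$ be a logarithm of $f$. If $\omega_\lambda$ is the pull-back of an invariant form, it has a potential $Q\circ\zeta$ with $Q$ hermitian, and $\mathcal D(x,y)=Q(\zeta(x)-\zeta(y))$. The commutator subgroup of $\pi_1(X)$ preserves $\zeta$, so it preserves $b_\lambda$ by the claim. This contradicts Lemma \ref{mono} for $B=G$.
\end{proof}

\section{Points of large height}

We first prove a Vojta-type inequality which does not involve $\cA$. At the end of the section we apply it to the sections $\sigma_k$.

\begin{thm}
\label{ineq}
Let $Y/\Qb$ be a projective variety of dimension $n\ge1$, $f:Y\to\bar G$ a morphism whose image meets $G$, and $L,D$ ample line bundles on $Y$. Suppose that for some $m\ge2$,
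$$\sum_{i=1}^m\pr_i^*(L-D)+\sum_{i=1}^{m-1}(f\circ\pr_i-f\circ\pr_{i+1})^*H$$
is big on a birational model of $Y^m$ on which the differences extend to morphisms to $\bar G$. Let $(x_j)$ be a generic sequence in $f^{-1}(G)(\Qb)$ which approaches $\Gamma$, with $h_D(x_j)\to\infty$. Then
$$\liminf_j\frac{h_L(x_j)}{h_D(x_j)}\ge\frac1{mn}.$$
\end{thm}

We use two known results. For positive integers $a_1,\dots,a_m$, put $d_i=a_i^2$, and define maps on $G^m$ by
$$\alpha_i=a_i\pr_i-a_{i+1}\pr_{i+1},\quad\beta_i=d_i\pr_i-d_{i+1}\pr_{i+1}\quad(1\le i<m).$$
Vojta's \emph{homogeneity theorem} \cite[Theorem 5.5]{Voj} concerns closed subvarieties $Z_1,\dots,Z_m$ of $G$, and a compactification of $\prod Z_i$ to which these maps extend. It states that any intersection number of top degree formed from the $\alpha_i^*N$ and $\beta_i^*M$ equals $\prod d_i^{\dim Z_i}$ times its value for $a_1=\dots=a_m=1$.

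The \emph{index} of a section at a smooth point of a product of $m$ varieties, with weights $(e_1,\dots,e_m)$, is the minimum of $\sum|\mu_i|/e_i$ over the monomials $\xi_1^{\mu_1}\cdots\xi_m^{\mu_m}$ in its Taylor expansion. Here $\xi_i$ is a system of local parameters on the $i$-th factor. We need Faltings' \emph{product theorem} \cite[Section 3]{Fal} in the following form, which results from the Corollary in \cite[Section 1]{Eve} by taking a Chow form. Given $m\ge2$, $b\ge1$ and $\iota_0>0$, there is $\kappa\ge1$ with the following property. Let $\Phi\ne0$ be a form over $\Qb$ on $(\PP^b)^m$ of multidegree $(e_i)$, with $e_i\ge\kappa e_{i+1}$, whose index with weights $(e_i)$ at an algebraic point $(p_i)$ is at least $\iota_0$. Then some $p_i$ is a zero of a form $\Psi\ne0$ with
\begin{equation}
\label{product}
\deg\Psi\le\kappa,\quad e_ih(\Psi)\le\kappa(h(\Phi)+e_1).
\end{equation}
The height of a form is the projective height of its coefficients.

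Fix a projective embedding of $Y$, with height $h$, and give $\cO(1)$ the standard metric defined by the maximum of the coordinates. The next lemma replaces the usual induction on product subvarieties.

\begin{lem}
\label{family}
After passing to a subsequence of $(x_j)$, there are an integer $1\le b\le n$, an affine variety $T$, a closed subvariety $\cZ\subseteq Y\times T$, points $u_j\in T(\Qb)$, and a linear projection $\pi$ to $\PP^b$ such that
\begin{itemize}
\item[(1)] $(x_j,u_j)$ is a generic sequence in $\cZ$, and $h(u_j)=o(h(x_j))$;
\item[(2)] $\pi\times\mathrm{id}:\cZ\to\PP^b\times T$ is a finite surjective morphism, and $\bar\cO(1)\preceq\pi^*\bar\cO(1)+C(h(u)+1)$ on every component of every fiber $\cZ_u$;
\item[(3)] for every $\kappa$ there is $\eta>0$ such that, for large $j$, no non-zero form of degree at most $\kappa$ and height at most $\eta h(x_j)$ vanishes at $\pi(x_j)$.
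\end{itemize}
\end{lem}

\begin{proof}
Consider all closed subsets $\cZ\subseteq Y\times T$, with $T$ affine, such that along some subsequence there are $u_j$ with $x_j\in\cZ_{u_j}$, $\dim\cZ_{u_j}\le b$ and $h(u_j)=o(h(x_j))$. For $b=n$ we can take $T$ to be a point. Choose $b$ minimal.

Replace $\cZ$ by a minimal closed subset containing infinitely many $(x_j,u_j)$, and $T$ by its image. Then (1) holds along a subsequence, and the generic fiber has dimension $b$. Choose linear forms $\pi_0,\dots,\pi_b$ without common zero on the generic fiber. After replacing $T$ by a principal open subset, which preserves (1), they have no common zero on $\cZ$. Each homogeneous coordinate then satisfies a homogeneous monic equation over $\cO(T)[\pi_0,\dots,\pi_b]$. Hence
$$\Vert x\Vert_v\le c_v\max(1,\Vert u\Vert_v)^C\Vert\pi(x)\Vert_v$$
on $\cZ$, with $c_v=1$ for almost all $v$. This gives (2). It also excludes $b=0$, which would give $h(x_j)=O(h(u_j)+1)$.

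If (3) fails, then along a subsequence $\pi(x_j)$ is a zero of a form of fixed degree and height $o(h(x_j))$, with one fixed coefficient equal to $1$. Adjoin the other coefficients to $T$, and the equation to $\cZ$. The new fibers have dimension less than $b$, which is a contradiction.
\end{proof}

For each place $v$ of $K$, choose a neighborhood $\Omega_v$ of $0$ in $G(\CC_v)$ as follows. If $v$ is archimedean, it is the exponential of a unit ball. If $v$ is finite, it is an open subgroup on which the $\ell_{\nu,v}$ vanish, and each of its cosets maps into one residue class of a fixed embedding of $G_0$ by a multiple of $N$. For almost all $v$ we take the kernel of reduction.

\begin{lem}
\label{radius}
Fix finitely many rational functions on $Y$. For large $j$, the map $\pi|_{\cZ_{u_j}}$ is \'etale at $x_j$. Moreover, there are $0<r_v\le1$, indexed by the places of a field of definition of $(x_j,u_j)$, with
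$$\sum_vn_v\log(1/r_v)\le Ch(x_j)$$
and the following property. The local inverse $\psi$ of $\pi|_{\cZ_{u_j}}$ through $x_j$ converges on the open polydisc of radius $r_v$ about $\pi(x_j)$. On this polydisc, the given functions composed with $\psi$ differ from their values at $x_j$ by less than $1$, and $f\circ\psi$ has values in $f(x_j)+\Omega_v$.
\end{lem}

\begin{proof}
By genericity we may work on any dense open subset $\cZ^\circ\subseteq\cZ$. Let $\xi$ be affine coordinates on $\PP^b$. By the primitive element theorem, we may take $\cZ^\circ$ to be defined by one equation in $(\xi,u,y)$, monic in $y$, together with $\Delta(\xi,u)\ne0$, where $\Delta$ is a multiple of the discriminant. We may assume that the given functions are regular on $\cZ^\circ$, and that $f$ maps it to $G$. Choose affine coordinates on $G$ centered at $0$. The coordinates of $f(p')-f(p)$ are quotients $\phi/\phi_0$ of regular functions of $(p,p')\in\cZ^\circ\times\cZ^\circ$. Here $\phi$ vanishes on the diagonal, and after shrinking $\cZ^\circ$, $\phi_0$ is invertible on the diagonal.

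Let $\Vert p\Vert_v$ be the maximum of $1$ and the absolute values of $\xi,u,y,\Delta^{-1}$ at $p$. Call a quantity \emph{admissible} if it has the form $(c_v\Vert p\Vert_v^C)^{-1}$, where the $c_v\ge1$ are independent of $p$ and almost all equal to $1$. By Hensel's lemma and its archimedean analog, the branch $y(\xi)$ through $p$ converges on a polydisc of admissible radius. On such a polydisc, each of the regular functions above is bounded by the inverse of an admissible quantity. By Schwarz's lemma, on a smaller polydisc of admissible radius they vary by less than any prescribed admissible quantity. Finally, $|\phi_0(p,p)|_v$ has an admissible lower bound. So an admissible radius has all the required properties. For $p=(x_j,u_j)$ we have $\sum n_v\log\Vert p\Vert_v\le Ch(x_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
Suppose that along a subsequence the ratio tends to $c_0<1/(mn)$. Fix a positive rational $c$ with $c_0<c<1/(mn)$. Since $\Gamma\otimes\R$ has finite dimension, \eqref{near} allows us to assume that $f(x_j)/h_D(x_j)$ is a Cauchy sequence for $\hh_M$, and that $f(x_j)/h_D(x_j)^{1/2}$ is a Cauchy sequence for $\hh_N^{1/2}$. Then we pass to the subsequence of Lemma \ref{family}. Choose nef metrics on $L$ and $D$. As $L$ is ample, after adding a constant we have $h_{\bar L}\ge2C_0h_{f^*\bar N}^{1/2}$ on $Y(\Qb)$.

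We will choose indices $j_1<\dots<j_m$ and then a large real number $R$. Put
$$y_i=x_{j_i},\quad h_i=h_D(y_i),\quad a_i=\lceil\sqrt{R/h_i}\rceil,\quad\Theta=\sum_id_i(h(u_{j_i})+1).$$
We require that $h_{i+1}\ge2\kappa h_i$, for a constant $\kappa\ge1$ to be fixed at the end, and that $y=(y_1,\dots,y_m)$ avoids a fixed proper closed subset of $Y^m$. This is possible with $j_1$ arbitrarily large, since the sequence is generic. No constant below depends on $\kappa$, on the $j_i$ or on $R$. We write $o(R)$ for a quantity whose ratio to $R$ is arbitrarily small when $j_1$ is large and $R$ is large in terms of the $j_i$. We keep the names $\alpha_i,\beta_i$ for their composites with $f^m$. Since $d_ih_i/R\to1$ as $R\to\infty$,
\begin{equation}
\label{small}
\Theta=o(R),\quad\hh_N(\alpha_i(y))=o(R),\quad\hh_M(\beta_i(y))=o(R).
\end{equation}

Let $Y_i$ be the component of $\cZ_{u_{j_i}}$ through $y_i$. It is smooth at $y_i$, and $\pi:Y_i\to\PP^b$ is finite and surjective of bounded degree. Let $W$ be a normal projective model of $\prod Y_i$, isomorphic to it near $y$, on which the $\alpha_i$ and $\beta_i$ extend. Its dimension is $w=mb\le mn$. On $W$, put
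$$\bar E_a=\sum_id_i\pr_i^*\bar L+\sum_{i<m}(\alpha_i^*\bar N+\beta_i^*\bar M),$$
$$\bar D_a=\sum_id_i\pr_i^*\bar D,\quad\bar P=\sum_id_i\pr_i^*\pi^*\bar\cO(1).$$
All three are nef. For $\bar E_a$ this follows from \eqref{neg}, the triangle inequality for $\hh_N^{1/2}$ on $G_0$, and the choice of $\bar L$.

The parallelogram law and the triangle inequality for $|\ell_{\nu,v}|$ give
$$\alpha_i^*\bar N\preceq2d_i\pr_i^*f^*\bar N+2d_{i+1}\pr_{i+1}^*f^*\bar N,$$
$$\beta_i^*\bar M\preceq d_i\pr_i^*f^*\bar M+d_{i+1}\pr_{i+1}^*f^*\bar M.$$
Fix an integer $e$ such that $\cO(e)-L-2f^*M-4f^*N$ and $\cO(e)-D$ are ample on $Y$. By Lemma \ref{family}(2),
\begin{equation}
\label{dom}
\bar E_a\preceq e\bar P+C\Theta,\quad\bar D_a\preceq e\bar P+C\Theta.
\end{equation}
Since $\bar P^{w+1}=0$, it follows that
\begin{equation}
\label{arith}
\bar E_a^w\bar D_a\le(e\bar P+C\Theta)^{w+1}\le C\Theta\prod d_i^b.
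\end{equation}

Next we estimate the geometric intersection numbers. Expand $E_a^w$ and $E_a^{w-1}D_a$, and represent the factors $L$ and $D$ by general hypersurface sections of the $Y_i$. The projection formula for $f$ and the homogeneity theorem give
$$E_a^w=E_1^w\prod d_i^b,\quad E_a^{w-1}D_a=E_1^{w-1}D_1\prod d_i^b,$$
where the subscript $1$ means $a=(1,\dots,1)$. The big line bundle in the hypothesis is represented by an effective $\Q$-divisor, and we choose $y$ outside its image and the image of the exceptional locus. Then $E_1-D_1$ is effective on the model of $\prod Y_i$. So $E_1^w\ge E_1^{w-1}D_1\ge D_1^w\ge C^{-1}$. As $wc\le mnc<1$, we obtain
\begin{equation}
\label{geom}
E_a^w-wcE_a^{w-1}D_a\ge C^{-1}\prod d_i^b.
\end{equation}

Put $\bar J=\bar E_a+C_1\Theta-c\bar D_a$. By \eqref{siu},
$$\widehat{\mathrm{vol}}(\bar J)\ge(w+1)\left(C_1\Theta(E_a^w-wcE_a^{w-1}D_a)-c\bar E_a^w\bar D_a\right).$$
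By \eqref{arith} and \eqref{geom}, this is positive for a large constant $C_1$. So $k\bar J$ has a non-zero small section $s$ for some sufficiently divisible $k$. On the other hand, \eqref{small} gives
\begin{equation}
\label{height}
h_{\bar J}(y)=-m(c-c_0)R+o(R).
\end{equation}

Let $\iota$ be the index of $s$ at $y$ with weights $(kd_i)$. We bound it from below. Apply Lemma \ref{radius} to the affine coordinates of embeddings of $Y$ by multiples of $L$ and $D$. It gives radii $r_{i,v}$ at $y_i$. On the product of these polydiscs, $kJ$ has an analytic frame whose logarithmic norm varies by at most $c_vkd_1$. Here $c_v$ depends only on the place of $K$ below $v$, and almost all $c_v$ are zero. For the terms $L$ and $D$, this follows from the bound on the coordinates. At a finite place, $\alpha_i$ and $\beta_i$ have values in single cosets of the group $\Omega_v$, which settles the other terms. At an archimedean place, $\alpha_i-\alpha_i(y)$ and $\beta_i-\beta_i(y)$ have logarithms of size $O(a_1)$ and $O(d_1)$. The pull-back of any translate of $\bar N$ to the Lie algebra has a frame whose logarithmic norm is a fixed quadratic function, and the $\ell_{\nu,v}$ are linear there. So the variation is again $O(kd_1)$.

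Take a monomial $\xi_1^{\mu_1}\cdots\xi_m^{\mu_m}$ which realizes $\iota$, in the parameters given by $\pi$. Its coefficient is a non-zero element $s_\mu$ of the fiber of $kJ$ at $y$, independent of the frame. Cauchy's inequality gives
$$\log\Vert s_\mu\Vert_v\le c_vkd_1+\sum_i|\mu_i|\log(1/r_{i,v}).$$
Summing over $v$, we find $-h_{\bar J}(y)\le C(d_1+\iota R)$. Since $d_1\le\Theta=o(R)$, \eqref{height} shows that $\iota\ge C^{-1}$.

It remains to pass to $(\PP^b)^m$. By \eqref{dom}, the bundle
$$(e+1)\bar P+C\Theta+1-\bar E_a+c\bar D_a$$
dominates $\bar P+1$, which is nef with positive self-intersection. So a multiple of it has a non-zero small section $s'$. After taking powers, which does not change $\iota$, we may assume that this multiple is $k$. Then $ss'$ is a small section of $k((e+1)\bar P+C\Theta)$.

Let $\Phi$ be the norm of $ss'$ under $W\to(\PP^b)^m$, and $\delta\le C$ the degree of this morphism. It is a non-zero form of multidegree $e_i=\delta k(e+1)d_i$. Its coefficients are bounded by its supremum on the unit polydisc, so $h(\Phi)\le Ck\Theta$. The pull-back of $\Phi$ is divisible by $s$, and the morphism is \'etale at $y$. So the index of $\Phi$ at $(\pi(y_i))$ with weights $(e_i)$ is at least a constant $\iota_0>0$.

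Now take $\kappa$ from the product theorem for $m,b,\iota_0$. By \eqref{product}, some $\pi(y_i)$ is a zero of a non-zero form $\Psi$ of degree at most $\kappa$ with
$$h(\Psi)\le C\kappa\Theta/d_i\le C\kappa h_i\Theta/R.$$
Since $\Theta=o(R)$, this contradicts Lemma \ref{family}(3).
\end{proof}

We return to the setting of Theorem \ref{main}.

\begin{prop}
\label{large}
Let $\lambda\in\Lambda_\R$ be non-zero, and let $(x_j)$ be a generic sequence in $X(\Qb)$ which approaches $\Gamma$, with $h(x_j)\to\infty$. Then $q_{x_j}(\lambda)/h(x_j)$ does not tend to $0$.
\end{prop}

\begin{proof}
We may assume that $h$ comes from an ample line bundle $D_0$ on a normal projective compactification $\bar X$ of $X$. Let $\varphi_k:X\to\PP^r$ be given by $\sigma_k$. Choose a normal projective model $X_k\to\bar X$, isomorphic over $X$, on which $f$ and $\varphi_k$ extend. Put $L_k=k^{-2}\varphi_k^*\cO(1)$. Take $m=n+1$ and $w=mn$, and consider on a model of $X_k^m$ the nef line bundles
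$$E_k=\sum_i\pr_i^*L_k+\sum_{i<m}(f\circ\pr_i-f\circ\pr_{i+1})^*H,\quad D'=\sum_i\pr_i^*D_0.$$

Let $\omega_H$ be a K\"ahler form in the class of $H$. By Proposition \ref{rigid}(1), there are $m$ points of $X(\CC)$ at which the kernels of $\omega_\lambda$ have trivial intersection. The semipositive form
$$\omega=\sum_i\pr_i^*\omega_\lambda+\sum_{i<m}(f\circ\pr_i-f\circ\pr_{i+1})^*\omega_H$$
is positive at this tuple, because the kernel of the second sum is the diagonal copy of $\mathrm{Lie}\,G_\CC$. The logarithm of the ratio of the Fubini--Study metric and the canonical metric of $\cL$ is bounded over compact subsets of $X(\CC)$. So the smooth semipositive curvature forms of $E_k$ have local potentials on $X(\CC)^m$ which converge uniformly to those of $\omega$. By the continuity of the Monge--Amp\`ere operator \cite{BT},
$$\liminf_kE_k^w\ge\int_{X(\CC)^m}\omega^w>0.$$

The number $k^2L_kD_0^{n-1}$ is the Weil height of $\sigma_k\in A(F)$ over the function field $F$. It differs from a quadratic form in $\sigma_k$ by a bounded amount, so $L_kD_0^{n-1}\le C$. By the geometric Siu inequality, $CD_0-L_k$ is big for a constant $C$ independent of $k$. Hence $E_k^{w-1}D'\le C$. By the same inequality, there is a rational $\delta>0$ such that $E_k-\delta D'$ is big for all large $k$.

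Choose an ample line bundle $D_k$ on $X_k$ so small that $k^{-2}D_0-D_k$ is big. Theorem \ref{ineq} applies to $L=L_k+D_k$ and $D=\delta D_0+D_k$. Since the sequence is generic, it gives
$$\liminf_j\frac{h_{L_k}(x_j)}{h(x_j)}\ge\frac{\delta}{mn}-\frac1{k^2}.$$
If $q_{x_j}(\lambda)=o(h(x_j))$, then the left side is at most $Ck^{-2}$, by \eqref{approx} and the Silverman--Tate theorem. This is absurd for large $k$.
\end{proof}

\section{Points of bounded height}

The counterpart of Proposition \ref{large} for bounded heights is the following.

\begin{prop}
\label{bounded}
Let $\lambda\in\Lambda_\R$ be non-zero, and let $(x_j)$ be a generic sequence in $X(\Qb)$ which approaches $\Gamma$, with $h(x_j)$ bounded. Then $q_{x_j}(\lambda)$ does not tend to $0$.
\end{prop}

Assume the contrary. Choose a finitely generated subgroup $\Gamma_0\subseteq\Gamma$ of the same rank. Let $K$ be a totally imaginary number field over which all data, including $\Lambda$ and $\Gamma_0$, are defined. Let $v$ be the place given by $K\subset\CC$. By \eqref{near}, we may assume that $f(x_j)$ converges to some $\gamma\in\Gamma_0\otimes\R$ for both seminorms.

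Choose $p_k\in\Gamma_0$ with $p_k-k\gamma$ bounded in $\Gamma_0\otimes\R$, and put $f_k=kf-p_k:X\to G$. Define adelic line bundles on $X$ over $K$ by
$$\bar M_k=k^{-1}f_k^*\bar M,\quad\bar N_k=k^{-2}f_k^*\bar N,\quad\bar L_k=k^{-2}\sigma_k^*\bar\cL.$$
Fix an integer $\rho\ge0$, and put
$$\bar E_k=\begin{cases}\bar M_k+k\bar N_k+C_0^2/k+\rho\bar L_k&\text{if }t>0,\\ \bar N_k+\rho\bar L_k&\text{if }t=0.\end{cases}$$
By \eqref{neg}, $\bar E_k$ is nef. By \eqref{approx} and the choice of $p_k$,
\begin{equation}
\label{tiny}
\limsup_jh_{\bar E_k}(x_j)\le C/k.
\end{equation}
Let $\delta_j$ be the uniform probability measure on the Galois orbit of $x_j$ over $K$, viewed in $X(\CC)$.

\begin{lem}
\label{equi}
For every smooth compactly supported function $\phi$ on $X(\CC)$,
$$\lim_{k\to\infty}\limsup_{j\to\infty}\left|\int\phi\,\delta_j-\frac1{\tilde E_k^n}\int\phi\,c_1(\bar E_k)_v^n\right|=0.$$
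\end{lem}

\begin{proof}
Let $\bar\cO(\phi)$ be the trivial bundle with $\Vert1\Vert_v=e^{-\phi}$. Write $\bar\cO(\phi)=\bar A_1-\bar A_2$ with $\bar A_1,\bar A_2$ nef. Put $s=k$ if $t>0$, and $s=1$ otherwise.

The Green function of $\bar M_k$ at a place $v'$ is $\sum_\nu|\ell_{\nu,v'}\circ f-\ell_{\nu,v'}(p_k)/k|$. So $\bar M_k\preceq f^*\bar M+C$. By the parallelogram law, $\bar L_k$ is dominated by a fixed multiple of the sum of the $\sigma^*\bar\cL$, with $\sigma$ in a basis of $\Lambda$. Hence there is a nef $\bar D$, independent of $k$, such that $s\bar N_k+\bar D$ dominates $\bar E_k+1$, $\bar A_1$ and $\bar A_2$. The bundle $\bar N_k$ is a quadratic polynomial in the bounded vector $p_k/k$. It comes from $G_0$, where its arithmetic self-intersection is zero. By the projection formula, intersection numbers with more than $g$ factors $\bar N_k$ vanish. Therefore
\begin{equation}
\label{growth}
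(s\bar N_k+\bar D)^{n+1}\le Cs^g,\quad C^{-1}s^g\le\tilde E_k^n\le Cs^g,
\end{equation}
where the lower bound comes from $M^tN^g>0$.

For a small rational $\eta>0$, apply \eqref{siu} to $\bar E_k+1+\eta\bar A_1$ and $\eta\bar A_2$. Since $(\bar E_k+1)^{n+1}\ge(n+1)\tilde E_k^n$, we get
$$\widehat{\mathrm{vol}}(\bar E_k+1+\eta\bar\cO(\phi))\ge(n+1)\left(\tilde E_k^n+\eta n_v\int\phi\,c_1(\bar E_k)_v^n-C\eta^2s^g\right).$$
This is positive for small $\eta$, uniformly in $k$. By \eqref{fund}, \eqref{tiny} and \eqref{growth},
$$\liminf_j\int\phi\,\delta_j\ge\frac1{\tilde E_k^n}\int\phi\,c_1(\bar E_k)_v^n-C\eta-\frac C{k\eta}.$$
Take $\eta$ of size $k^{-1/2}$, and apply the same argument to $-\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
The measures $\delta_j$ do not depend on $\rho$. So Lemma \ref{equi} and \eqref{growth} show that the limits of $s^{-g}c_1(\bar E_k)_v^n$ for different $\rho$ are proportional. We compute these limits by \cite{BT}. Let $\omega_N$ be the curvature of $\bar N$, which is translation invariant. We omit $f^*$ from the notation.

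Suppose that $t>0$. Let $\mu_\nu$ be the curvature current of the potential $|\ell_{\nu,v}-\ell_{\nu,v}(\gamma)|$. It is positive, it is supported on $\{\ell_{\nu,v}=\ell_{\nu,v}(\gamma)\}$, and $\mu_\nu^2=0$. Taking $\rho=0$ and $\rho=1$, we find that
$$\omega_N^g\wedge\mu_1\wedge\dots\wedge\mu_t\quad\text{and}\quad\omega_N^g\wedge(\mu_1+\dots+\mu_t+\omega_\lambda)^t$$
are proportional. So the positive measure
$$\omega_\lambda\wedge\omega_N^g\wedge\mu_2\wedge\dots\wedge\mu_t$$
is supported on $\{\ell_{1,v}=\ell_{1,v}(\gamma)\}$. Let $B$ be the first factor of $\Gm^t$. The current $\omega_N^g\wedge\mu_2\wedge\dots\wedge\mu_t$ is the pull-back of a non-zero measure $\mu$ on $(G/B)(\CC)$, namely a Haar measure on a coset of the maximal compact subgroup. The displayed measure is the integral, with respect to $\mu$, of the restrictions of $\omega_\lambda$ to the curves $f^{-1}(Z)$, where $Z$ runs over the cosets of $B$. Each $Z$ meets $\{\ell_{1,v}=\ell_{1,v}(\gamma)\}$ in a circle. Hence $\omega_\lambda$ vanishes on $f^{-1}(Z)$ for almost every $Z$. As $\mu$ has continuous potentials, it gives no mass to proper subvarieties, so some such $Z$ is a generic coset. Then $b_\lambda$ is locally constant on $f^{-1}(Z)$, which contradicts Lemma \ref{mono}.

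Suppose that $t=0$. Then $(\omega_N+\rho\omega_\lambda)^n$ is a constant multiple of $\omega_N^n$ for every $\rho$. So the trace of $\omega_\lambda$ with respect to the flat metric $\omega_N$ is constant. A local potential of $\omega_\lambda$ therefore has constant Laplacian, and the coefficients of $\omega_\lambda$ in an invariant frame are harmonic functions on $X(\CC)$. They are bounded, since $\omega_\lambda$ is semipositive with constant trace.

Let $\phi$ be the real or imaginary part of such a coefficient. The function $y\mapsto\max_{f(x)=y}\phi(x)$ is bounded and subharmonic on $U(\CC)$. It extends subharmonically to the compact manifold $G(\CC)$, so it is constant. Thus $\phi$ attains its maximum, and it is constant. So $\omega_\lambda$ is the pull-back of an invariant form, which contradicts Proposition \ref{rigid}(2).
\end{proof}

\section{Proof of the main theorem}

We first deduce Theorem \ref{Main} from Theorem \ref{main}, and then prove the latter.

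\begin{proof}[Proof of Theorem \ref{Main}]
By the Mordell--Lang plus Bogomolov theorem for semiabelian varieties \cite{Poo,Rem}, a proper closed subset of $G$ meets $\Gamma_\epsilon$, for small $\epsilon$, inside a finite union of proper cosets. So it suffices to show that the exceptional set is not Zariski dense for some $\epsilon>0$, and we may shrink $X$. Torsion sections specialize injectively, so we only need injectivity on $A(F)\otimes\Q$. This is compatible with isogenies and products. Hence we may assume that $A$ is simple over $F$.

Choose a maximal semiabelian subvariety $B\subseteq G$ such that $A$ is isogenous to $A'_F$, for an abelian variety $A'$ over $F_B=\Qb(G/B)$. We allow $B=0$, and we may assume that $A=A'_F$.

We claim that $A'(F)=A'(F_B)$. An element of $A'(F)$ is a morphism to $A'$ from the generic fiber of $G\to G/B$, which is a torsor under $B$. Its linear part is a homomorphism $B_{F_B}\to A'$. This factors through the abelian quotient $B_0$ of $B$. Since $B_0$ is isogenous to an abelian subvariety of $G_0$, there is a surjective homomorphism $G\to B_0$. The hypothesis $\mathrm{Hom}_F(G_F,A)=0$ now forces the linear part to vanish, and the claim follows.

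If $B=G$, all sections are constant and every specialization is injective. Otherwise, extend $A'$ to an abelian scheme over a dense open subset of $G/B$. For $B'\supsetneq B$, the $F_B/F_{B'}$-trace of $A'$ is trivial. Indeed, a non-zero trace would become isogenous to the simple variety $A'$ over $F_B$, against the maximality of $B$. So Theorem \ref{main} applies on $G/B$ to the image $\Gamma'$ of $\Gamma$. It shows that specialization is injective on $A'(F_B)\otimes\Q$ at all points of $\Gamma'_{\epsilon'}$ outside a proper closed subset, for some $\epsilon'>0$. The quotient map increases canonical heights by at most a constant factor, so it sends $\Gamma_\epsilon$ into $\Gamma'_{\epsilon'}$ for small $\epsilon$. The exceptional set then lies in the preimage of a proper closed subset of $G/B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem fails. There are only countably many closed subsets of $X$ over $\Qb$. So there are a generic sequence $(x_j)$ and vectors $\lambda_j\in\Lambda_\R$ of norm $1$ with
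$$f(x_j)\in\mathcal C(\Gamma,1/j),\quad q_{x_j}(\lambda_j)<\frac{1+h(x_j)}j.$$
After passing to a subsequence, $\lambda_j$ converges to a vector $\lambda$ of norm $1$, and $h(x_j)$ either is bounded or tends to infinity. By \eqref{upper},
$$q_{x_j}(\lambda)\le2q_{x_j}(\lambda_j)+2q_{x_j}(\lambda-\lambda_j)=o(1+h(x_j)).$$
This contradicts Proposition \ref{bounded} in the first case and Proposition \ref{large} in the second.
\end{proof}

\begin{thebibliography}{BCGT26}

\bibitem[BC17]{BC1} F. Barroero and L. Capuano. Unlikely intersections in products of families of elliptic curves and the multiplicative group. \emph{Q. J. Math.}, 68, 2017.

\bibitem[BC20]{BC2} F. Barroero and L. Capuano. Unlikely intersections in families of abelian varieties and the polynomial Pell equation. \emph{Proc. Lond. Math. Soc.}, 120, 2020.

\bibitem[BCGT26]{BCGT} F. Barroero, L. Capuano, T. Ge, and F. Tropeano. Degeneracy loci and unlikely intersections in abelian schemes. arXiv:2610.06518.

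\bibitem[BT82]{BT} E. Bedford and B. A. Taylor. A new capacity for plurisubharmonic functions. \emph{Acta Math.}, 149, 1982.

\bibitem[Cal53]{Cal} E. Calabi. Isometric imbedding of complex manifolds. \emph{Ann. of Math.}, 58, 1953.

\bibitem[CL00]{CL} A. Chambert-Loir. Points de petite hauteur sur les vari\'et\'es semi-ab\'eliennes. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 33, 2000.

\bibitem[Con06]{Con} B. Conrad. Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem. \emph{Enseign. Math.}, 52, 2006.

\bibitem[Del71]{Del} P. Deligne. Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES}, 40, 1971.

\bibitem[DGH21]{DGH} V. Dimitrov, Z. Gao, and P. Habegger. Uniformity in Mordell--Lang for curves. \emph{Ann. of Math.}, 194, 2021.

\bibitem[DM24]{DM} L. DeMarco and N. M. Mavraki. Elliptic surfaces and intersections of adelic $\R$-divisors. \emph{J. Eur. Math. Soc.}, 26, 2024.

\bibitem[Eve95]{Eve} J.-H. Evertse. An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma. \emph{Acta Arith.}, 73, 1995.

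\bibitem[Fal91]{Fal} G. Faltings. Diophantine approximation on abelian varieties. \emph{Ann. of Math.}, 133, 1991.

\bibitem[Ge24]{Ge} T. Ge. Intersecting subvarieties of abelian schemes with group subschemes I. arXiv:2411.16108.

\bibitem[Hol16]{Hol} D. Holmes. Torsion points and height jumping in higher-dimensional families of abelian varieties. arXiv:1604.04563.

\bibitem[K\"uh22]{Kuh} L. K\"uhne. Points of small height on semiabelian varieties. \emph{J. Eur. Math. Soc.}, 24, 2022.

\bibitem[Lev26]{Lev} A. Levin. A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences. arXiv:2612.27652.

\bibitem[Mas89]{Mas} D. Masser. Specializations of finitely generated subgroups of abelian varieties. \emph{Trans. Amer. Math. Soc.}, 311, 1989.

\bibitem[N\'er52]{Ner} A. N\'eron. Probl\`emes arithm\'etiques et g\'eom\'etriques rattach\'es \`a la notion de rang d'une courbe alg\'ebrique dans un corps. \emph{Bull. Soc. Math. France}, 80, 1952.

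\bibitem[Poo99]{Poo} B. Poonen. Mordell--Lang plus Bogomolov. \emph{Invent. Math.}, 137, 1999.

\bibitem[R\'em03]{Rem} G. R\'emond. Approximation diophantienne sur les vari\'et\'es semi-ab\'eliennes. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 36, 2003.

\bibitem[Sil83]{Sil} J. H. Silverman. Heights and the specialization map for families of abelian varieties. \emph{J. Reine Angew. Math.}, 342, 1983.

\bibitem[Ull98]{Ull} E. Ullmo. Positivit\'e et discr\'etion des points alg\'ebriques des courbes. \emph{Ann. of Math.}, 147, 1998.

\bibitem[Voj96]{Voj} P. Vojta. Integral points on subvarieties of semiabelian varieties, I. \emph{Invent. Math.}, 126, 1996.

\bibitem[Won14]{Won} W. P. Wong. Heights and the specialization map for families of elliptic curves over $\PP^n$. arXiv:1409.3255.

\bibitem[Yu23]{Yu} J. Yu. An explicit uniform Mordell conjecture over function fields of characteristic zero. arXiv preprint, 2023.

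\bibitem[Yua08]{Yuan08} X. Yuan. Big line bundles over arithmetic varieties. \emph{Invent. Math.}, 173, 2008.

\bibitem[Yua25]{Yuan25} X. Yuan. On Vojta's proof of the Mordell conjecture. arXiv preprint, 2025.

\bibitem[YZ21]{YZ} X. Yuan and S.-W. Zhang. Adelic line bundles on quasi-projective varieties. arXiv:2105.13587.

\bibitem[Zha95]{Zha95} S.-W. Zhang. Small points and adelic metrics. \emph{J. Algebraic Geom.}, 4, 1995.

\bibitem[Zha98]{Zha98} S.-W. Zhang. Equidistribution of small points on abelian varieties. \emph{Ann. of Math.}, 147, 1998.

\end{thebibliography}

\end{document}
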